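\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{alg}[thm]{Algorithm}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\dz}[1]{\langle #1\rangle}

\title[Computability for algebraic Julia sets]{Computability for Julia Sets of Polynomials with Algebraic Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Braverman and Yampolsky constructed quadratic polynomials with computable coefficients whose Julia sets are not computable. We show that this cannot happen when the coefficients are algebraic. One algorithm computes the Julia set of every polynomial with algebraic coefficients, and of every rational map with algebraic coefficients and no Herman ring. The main step concerns arbitrary rational maps: the Julia set is computable from the coefficients and the Brjuno sums of the rotation numbers of the Siegel disks and Herman rings, provided these sums are finite. Consequently, a Julia set can be non-computable only in the presence of a Liouville rotation number. Our scheme resembles the one that Boyd and Wolf used for Axiom A skew products, with a test for rotation domains in place of their test for hyperbolicity, and a KAM estimate in place of the shadowing lemma.
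\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

This paper settles the computability of Julia sets for polynomials whose coefficients can be written down exactly, as rational or algebraic numbers.

A compact set is computable if a program can draw it with any requested accuracy. For Julia sets much is known; see \cite{BY2009,RY} for overviews. Hyperbolic and parabolic Julia sets are computable in polynomial time \cite{Br2005,Br2006}. Binder, Braverman and Yampolsky proved that the Julia set of a rational map without Siegel disks or Herman rings is computable from its coefficients \cite{BBY}. On the other hand, Braverman and Yampolsky found quadratic polynomials with a Siegel disk whose Julia sets are not computable \cite{BY2006}, even with computable coefficients \cite{BY2008}.

These negative examples come from a diagonalization. They leave open whether a parameter that one can type into a computer may be equally bad. Siegel disks do occur at such parameters: $z^2+0.37+0.16i$ has one (Example~\ref{exmp:decimal}). For a quadratic polynomial with a Siegel disk, the Julia set is computable exactly when the conformal radius of the disk is computable \cite{BBY}. The unconditional positive results known to us verify this by geometric control of the boundary of the disk. Such control is available for rotation numbers of bounded type \cite{Petersen} and for a class of full measure \cite{PZ}, but we know of no way to place the rotation number of an algebraic map in either class. Another route, for quadratic polynomials with a fixed Siegel disk, goes through the continuous function of Buff and Ch\'eritat \cite{BC}, and rests on the conjecture that this function is computable; see \cite{BY2009,RY}. We know of no general positive result for Siegel disks in higher degree, or for Herman rings.

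A related approach appears in the work of Boyd and Wolf \cite{BW} on Axiom A polynomial skew products of $\bC^2$. They enclose the invariant set in shrinking unions of boxes. They then run a finite test for hyperbolicity, which is eventually passed when the map is Axiom A, and which yields the constants needed to turn pseudo-orbits into true orbits. For the saddle sets, they stop refining once every remaining box is near a computed periodic point. We show that a similar scheme works on rotation domains, where there is no hyperbolicity at all. The object tested is an approximate conjugacy to a rotation, and we prove that it lies near a true one.

\subsection{Statement of the Results}

All rational maps below have degree at least two. We write $J(f)$ and $F(f)$ for the Julia and Fatou sets of $f$. An algebraic number is given to a machine by its minimal polynomial and a rational disk isolating it from the other roots. Our main result is the following.

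\begin{thm}\label{thm:main}
There is a Turing machine which, given a polynomial $f$ with algebraic coefficients and an integer $n\geq1$, outputs a finite set within Hausdorff distance $2^{-n}$ of $J(f)$. The same machine does this for every rational map with algebraic coefficients that has no Herman ring, and hence for every quadratic rational map with algebraic coefficients.
\end{thm}

The machine receives no information about the dynamics of $f$. It is essential that the coefficients are given exactly. Since $J(f)$ is discontinuous in $f$ at polynomials with a Siegel disk \cite{Douady}, no single machine can succeed from approximations of the coefficients alone.

Theorem~\ref{thm:main} rests on a method that applies to arbitrary complex coefficients. Let $\theta\in(0,1)$ be irrational, and let $q_0=1,q_1,q_2,\dots$ be the denominators of its convergents. Its \emph{Brjuno sum} is
\[
B(\theta)=\sum_{n\geq0}\frac{\log q_{n+1}}{q_n},
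\]
and $\theta$ is a \emph{Brjuno number} if this sum is finite.

\begin{thm}\label{thm:brjuno}
Let $f$ be a rational map whose cycles of Siegel disks and Herman rings have Brjuno rotation numbers $\theta_1,\dots,\theta_s$. Then $J(f)$ is computable by a Turing machine with oracles for the coefficients of $f$ and for $B(\theta_1),\dots,B(\theta_s)$.
\end{thm}

Here the machine may depend on $f$, as is usual in this subject. The case $s=0$ is the theorem of \cite{BBY}. The examples of \cite{BY2006} show that the oracles for the Brjuno sums cannot be dropped in general. They can be dropped for Diophantine rotation numbers.

\begin{cor}\label{cor:dioph}
If all Siegel disks and Herman rings of a rational map $f$ have Diophantine rotation numbers, then $J(f)$ is computable from the coefficients of $f$. In particular, the set of $c\in\bC$ for which the Julia set of $z^2+c$ is not computable from $c$ has Hausdorff dimension zero.
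\end{cor}

Our analytic tool, Proposition~\ref{prop:kam}, is a version with explicit constants of the linearization theorem for holomorphic perturbations of a rotation, due to Arnold \cite{Arnold} for Diophantine numbers and to Risler \cite{Risler} for Brjuno numbers. Its proof uses the slowly converging iteration of R\"ussmann \cite{Russmann} and P\"oschel \cite{Poschel}. The idea of applying such a theorem to a computed approximate conjugacy, to obtain bounds that approach the optimal ones, goes back to computer-assisted KAM theory, in particular to de la Llave and Rana \cite{LR}. It is also well known that Baker's theorem makes algebraic multipliers Diophantine. Our contribution is to build from these ingredients a test that exhausts every rotation domain with Brjuno rotation number, and to deduce the three results above.

The paper is organized as follows. Section~\ref{sec:prelim} reviews computability (subsection~\ref{sec:comp}), Fatou components (subsection~\ref{sec:fatou}) and Brjuno sums (subsection~\ref{sec:arith}), and proves the KAM estimate (subsection~\ref{sec:kam}). Subsection~\ref{sec:rot} gives the algorithm for rotation domains. Subsection~\ref{sec:julia} gives the algorithm for Julia sets and proves Theorem~\ref{thm:brjuno} and Corollary~\ref{cor:dioph}. Section~\ref{sec:algebraic} proves Theorem~\ref{thm:main}.

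\section{Background/Preliminaries}\label{sec:prelim}

\subsection{Computability}\label{sec:comp}

We give $\Chat$ the chordal metric $d$, with diameter $2$. An \emph{ideal point} is a point of $\bQ(i)\cup\{\infty\}$. An \emph{ideal ball} is an open ball with ideal center and radius $2^{-j}$, $j\geq0$. An \emph{oracle} for a number returns, on request $n$, an approximation in $\bQ(i)$ with error less than $2^{-n}$.

\begin{defn}
A non-empty compact set $C\subset\Chat$ is \emph{computable} if some Turing machine, on input $n$, outputs a finite set of ideal points within Hausdorff distance $2^{-n}$ of $C$. An open set is \emph{lower semi-computable} if some Turing machine lists ideal balls whose union is that set.
\end{defn}

We say \emph{computable from} certain numbers when the machine has oracles for them. ``From $f$'' means from the coefficients of $f$. A condition is \emph{semi-decidable} if some machine halts exactly when it holds. We use the following standard facts; see \cite{BY2009,Weihrauch}.

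\begin{itemize}
\item The maximum and minimum of a computable real function on a computable compact set are computable. Strict inequalities between computable reals are semi-decidable.
\item The inclusion of a computable compact set in a lower semi-computable open set is semi-decidable. Lower semi-computability is preserved by preimages under computable maps.
\item The zeros on $\Chat$ of a non-zero homogeneous form of known degree are computable from its coefficients, as an unordered list. A particular zero is computable once an isolating ideal ball is given.
\item Algebraic numbers can be added, multiplied, divided and tested for equality exactly. The roots of a polynomial with algebraic coefficients can be found exactly, and real algebraic numbers can be compared.
\end{itemize}

\subsection{Fatou components and rotation domains}\label{sec:fatou}

A Fatou component $U$ of period $k$ is a \emph{rotation domain} if there are a round disk or annulus $\Delta$ centered at $0$, a conformal isomorphism $h\colon\Delta\to U$, and an irrational $\theta\in(0,1)$, such that
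\begin{equation}\label{eq:lin}
f^k(h(z))=h(\lambda z),\qquad \lambda=e^{2\pi i\theta}.
\end{equation}
It is a \emph{Siegel disk} or a \emph{Herman ring} according to the shape of $\Delta$, and $\theta$ is its \emph{rotation number}. For a ring, $\theta$ is defined up to replacement by $1-\theta$, which does not change $B(\theta)$. By the theorems of Siegel and Brjuno, a periodic point with multiplier $e^{2\pi i\theta}$ and $B(\theta)<\infty$ is the center of a Siegel disk.

\begin{thm}[Fatou, Julia, Sullivan, Shishikura; see \cite{Milnor,Shishikura}]\label{thm:class}
Let $f$ be a rational map. The repelling periodic points are dense in $J(f)$. Every Fatou component is mapped by an iterate of $f$ onto a periodic one. There are finitely many periodic components, and each is an immediate attracting basin, an immediate parabolic basin, or a rotation domain. Polynomials and quadratic rational maps have no Herman rings.
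\end{thm}

\subsection{Brjuno sums}\label{sec:arith}

Let $\dz{x}$ be the distance from $x\in\bR$ to the nearest integer, so that $|e^{2\pi ix}-1|\geq4\dz{x}$. For $n\geq1$, the convergents of $\theta$ satisfy (see \cite{Khinchin})
\begin{equation}\label{eq:cf}
\dz{m\theta}>\frac1{2q_n}\ \text{ if } 0<|m|<q_n,\qquad
\dz{q_n\theta}<\frac1{q_{n+1}},\qquad q_n\geq2^{(n-1)/2}.
\end{equation}
Also $q_2\geq2$ and $q_3\geq3$. We denote the tails of the Brjuno sum by
\[
B_M(\theta)=\sum_{n\geq M}\frac{\log q_{n+1}}{q_n}.
\]
As $\theta$ is irrational, the $q_n$ are computable from $\theta$. Hence the tails are computable from $\theta$ and $B(\theta)$.

The number $\theta$ is \emph{Diophantine} if for some integer $\kappa$
\begin{equation}\label{eq:dioph}
\dz{q\theta}\geq q^{-\kappa}\qquad\text{for all } q\geq2,
\end{equation}
and it is \emph{Liouville} otherwise.

\begin{lem}\label{lem:dioph}
One Turing machine computes $B(\theta)$ from an oracle for $\theta$ and an integer $\kappa$ satisfying \eqref{eq:dioph}.
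\end{lem}

\begin{proof}
For $n\geq2$, \eqref{eq:cf} and \eqref{eq:dioph} give $q_{n+1}\leq q_n^\kappa$. Since $\log x\leq\sqrt x$, the $n$-th term of the sum is at most $\kappa q_n^{-1/2}\leq\kappa2^{-(n-1)/4}$. Thus $B_M(\theta)\leq8\kappa2^{-M/4}$ for $M\geq2$, and the partial sums converge at a known rate.
\end{proof}

We need Baker's theorem in the following form, which is contained in the explicit estimate of \cite{BakerW}.

\begin{thm}\label{thm:baker}
Let $\alpha_1,\alpha_2\neq0,1$ be algebraic numbers with chosen logarithms. There is an integer $C$, effectively computable from these data, such that
\[
|b_1\log\alpha_1+b_2\log\alpha_2|\geq\max\{|b_1|,|b_2|,3\}^{-C}
\]
for all integers $b_1,b_2$ for which the left side is non-zero.
\end{thm}

\begin{cor}\label{cor:baker}
One Turing machine computes $\theta$ and $B(\theta)$ from an algebraic number $\lambda=e^{2\pi i\theta}$, $\theta\in(0,1)$, that is not a root of unity.
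\end{cor}

\begin{proof}
Take $\alpha_1=\lambda$ and $\alpha_2=-1$, with logarithms $2\pi i\theta$ and $\pi i$. For $q\geq2$, let $p$ be the integer nearest to $q\theta$, and take $(b_1,b_2)=(q,-2p)$. The maximum in Theorem~\ref{thm:baker} is at most $2q\leq q^2$, so $2\pi\dz{q\theta}\geq q^{-2C}$. Hence \eqref{eq:dioph} holds with $\kappa=2C+3$, and Lemma~\ref{lem:dioph} applies.
\end{proof}

\subsection{Preliminaries for computability of rotation domains}\label{sec:kam}

We treat disks and annuli together by passing to strips. Let $I$ be an interval $[a,b]$ or $[a,\infty)$; in the second case we write $b=\infty$. For $\sigma\in\bR$, let $I_\sigma$ be the interval with endpoints $a+\sigma$ and $b-\sigma$. Put
\[
S(I)=\{\zeta\in\bC:\operatorname{Im}\zeta\in I\},\qquad
A(I)=\{z\in\bC: e^{-2\pi b}\leq|z|\leq e^{-2\pi a}\}.
\]
For a Fourier series $u(\zeta)=\sum_m u_me^{2\pi im\zeta}$, define
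\[
\norm{u}_I=\sum_m|u_m|\,\omega_m(I),\qquad \omega_m(I)=\sup_{y\in I}e^{-2\pi my},
\]
with $0\cdot\infty=0$. The series of finite norm form a Banach algebra $\cW(I)$. If $b=\infty$, they have no modes with $m<0$. Every $u\in\cW(I)$ is continuous on $S(I)$, holomorphic in its interior, and bounded by $\norm{u}_I$. Real translations preserve the norm, and
\begin{equation}\label{eq:weights}
\omega_m(I_\sigma)=e^{-2\pi|m|\sigma}\omega_m(I).
\end{equation}

\begin{lem}\label{lem:norm}
Let $\sigma>0$, with $I_\sigma$ non-empty.
\begin{enumerate}
\item If $u\in\cW(I)$, then $\norm{u'}_{I_\sigma}\leq\sigma^{-1}\norm{u}_I$.
\item If $u,u'\in\cW(I)$ and $\norm{v_1}_{I_\sigma},\norm{v_2}_{I_\sigma}\leq\sigma$, then
\[
\norm{u\circ(\id+v_1)-u\circ(\id+v_2)}_{I_\sigma}\leq\norm{u'}_I\norm{v_1-v_2}_{I_\sigma}.
\]
\item If $\sigma\leq1$, and $u$ is $1$-periodic, holomorphic and bounded by $\eta$ in the interior of $S(I)$, then $\norm{u}_{I_\sigma}\leq2\eta/\sigma$.
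\end{enumerate}
\end{lem}

\begin{proof}
Item (1) follows from \eqref{eq:weights} and $xe^{-\sigma x}\leq1/\sigma$.

If $\norm{v}_{I_\sigma}\leq\sigma$, the norm of $e^{2\pi im(\zeta+v(\zeta))}$ in $\cW(I_\sigma)$ is at most $\omega_m(I_\sigma)e^{2\pi|m|\sigma}=\omega_m(I)$. Hence $\norm{u'\circ(\id+v)}_{I_\sigma}\leq\norm{u'}_I$. Integrating along the segment from $v_2$ to $v_1$ gives (2).

In (3), the integral formula for $u_m$ gives $|u_m|\omega_m(I)\leq\eta$. Therefore $\norm{u}_{I_\sigma}\leq\eta\sum_me^{-2\pi|m|\sigma}\leq\eta(1+1/(\pi\sigma))\leq2\eta/\sigma$.
\end{proof}

A map close to the translation by $\theta$ need not be conjugate to it, since it may be another translation. The next condition excludes this.

\begin{defn}
A map $G$ has \emph{drift $\theta$ in an interval $K$} if there is a constant $C$ such that, for every $T\geq1$, some orbit segment $\zeta_0,\dots,\zeta_T$ of $G$ lies in $S(K)$ and satisfies $|\zeta_T-\zeta_0-T\theta|\leq C$.
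\end{defn}

\begin{lem}\label{lem:step}
Let $q=q_n$ with $n\geq1$, and let $\sigma=1/q$. Suppose that $G=\id+\theta+u$ satisfies $\norm{u}_I\leq\ep\leq1/(100q^2)$ and has drift $\theta$ in an interval $K\subset I_{3\sigma}$. Then there are maps $H=\id+v$ and $\widetilde G=\id+\theta+\tilde u$ such that:
\begin{enumerate}
\item $v$ is a trigonometric polynomial with $\norm{v}_I\leq\sigma$;
\item $G\circ H=H\circ\widetilde G$ on $S(I_{2\sigma})$;
\item $\widetilde G$ has drift $\theta$ in $K_{-\sigma}$;
\item $\norm{\tilde u}_{I_{2\sigma}}\leq\ep/2$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $u=u_0+u^<+u^>$, where $u^<$ contains the modes $0<|m|<q$ and $u^>$ the modes $|m|\geq q$. With $\lambda=e^{2\pi i\theta}$, set
\[
v(\zeta)=\sum_{0<|m|<q}\frac{u_m}{\lambda^m-1}e^{2\pi im\zeta},
\qquad\text{so that}\qquad v(\zeta+\theta)-v(\zeta)=u^<(\zeta).
\]
By \eqref{eq:cf}, these denominators have modulus at least $2/q$. Hence
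\[
\norm{v}_I\leq q\ep/2\leq\sigma,\qquad \norm{v'}_I\leq\pi q^2\ep\leq1/25,
\]
which gives (1).

Equation (2) is equivalent to $\tilde u=\mathcal T(\tilde u)$, where
\[
\mathcal T(w)=u_0+u^>+\big[u\circ(\id+v)-u\big]-\big[v\circ(\id+\theta+w)-v\circ(\id+\theta)\big].
\]
Consider $\mathcal T$ on the ball $\norm{w}_{I_{2\sigma}}\leq2\ep$, and measure all terms in $\cW(I_{2\sigma})$. By \eqref{eq:weights}, the norm of $u^>$ is at most $e^{-4\pi}\ep\leq\ep/100$. By Lemma~\ref{lem:norm}, the first bracket has norm at most $\norm{u'}_{I_\sigma}\norm{v}_I\leq q^2\ep^2/2\leq\ep/200$. Since $2\ep\leq2\sigma$, the same lemma shows that the second bracket has norm at most $2\ep/25$ and is $\frac1{25}$-Lipschitz in $w$. As $|u_0|\leq\ep$, the map $\mathcal T$ is a contraction of the ball into itself. Its fixed point $\tilde u$ gives (2) and satisfies
\begin{equation}\label{eq:const}
\norm{\tilde u-u_0}_{I_{2\sigma}}\leq\ep/10.
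\end{equation}

The map $H$ is injective on the convex set $S(I)$, because $|v'|\leq1/25$ there. Each $\zeta\in S(K)$ has a preimage $\tilde\zeta$ within distance $\sigma$, namely the fixed point of the contraction $\xi\mapsto\zeta-v(\xi)$ of the closed disk of radius $\sigma$ about $\zeta$. It lies in $S(K_{-\sigma})\subset S(I_{2\sigma})$.

Let $\zeta_0,\dots,\zeta_T$ be an orbit segment as in the definition of drift. The points $\widetilde G(\tilde\zeta_j)$ and $\tilde\zeta_{j+1}$ lie in $S(I)$, and by (2) both are mapped by $H$ to $\zeta_{j+1}$. So they are equal, and the $\tilde\zeta_j$ form an orbit segment of $\widetilde G$. Moreover,
\[
\Big|\sum_{j<T}\tilde u(\tilde\zeta_j)\Big|=|\tilde\zeta_T-\tilde\zeta_0-T\theta|\leq C+2\sigma.
\]
This proves (3). Dividing by $T$, letting $T\to\infty$ and using \eqref{eq:const}, we get $|u_0|\leq\ep/10$. Now \eqref{eq:const} gives (4).
\end{proof}

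Iterating the lemma gives the statement that plays the role of shadowing.

\begin{prop}\label{prop:kam}
Let $\theta$ be a Brjuno number, $M\geq2$, and $\delta\geq3B_M(\theta)$. Suppose that $G=\id+\theta+u$ satisfies
\[
\norm{u}_I\leq\frac1{100q_M^2}
\]
and has drift $\theta$ in $I_{3\delta}$. Then the forward orbit of every point of $S(I_{4\delta})$ stays in $S(I)$.
\end{prop}

\begin{proof}
For $j\geq0$, let $\ep_j=2^{-j}/(100q_M^2)$. Let $n(j)\geq M$ be the largest $n$ with $\ep_j\leq1/(100q_n^2)$, and put $\sigma_j=1/q_{n(j)}$. We have $n(j)=n$ exactly when $q_n^2\leq2^jq_M^2<q_{n+1}^2$. Since $q_n\geq2$, the number of such $j$ is at most
\[
2\log_2(q_{n+1}/q_n)+1\leq3\log q_{n+1}.
\]
Thus the partial sums $s_j=\sigma_0+\dots+\sigma_{j-1}$ are at most $3B_M(\theta)\leq\delta$.

We construct maps $G_j$, starting from $G_0=G$, such that $G_j-\id-\theta$ has norm at most $\ep_j$ in $\cW(I_{2s_j})$ and $G_j$ has drift $\theta$ in $I_{3\delta-s_j}$. The inequality $s_{j+1}\leq\delta$ gives $I_{3\delta-s_j}\subset I_{2s_j+3\sigma_j}$. So Lemma~\ref{lem:step} applies to $G_j$ with $q=q_{n(j)}$, and produces $H_j$ and $G_{j+1}$.

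The entire map $H_j$ moves points of $S(I_{2s_j})$ by at most $\sigma_j$, so it maps $S(I_{2s_{j+1}})$ into $S(I_{2s_j})$. By induction, $\Phi_j=H_0\circ\dots\circ H_{j-1}$ satisfies
\[
|\Phi_j-\id|\leq s_j\leq\delta,\qquad G\circ\Phi_j=\Phi_j\circ G_j\qquad\text{on } S(I_{2s_j}).
\]
By Montel's theorem, a subsequence converges locally uniformly in the interior of $S(I_{2\delta})$ to a holomorphic map $\Phi$. Since $G_j\to\id+\theta$ uniformly there, we obtain
\[
|\Phi-\id|\leq\delta,\qquad G(\Phi(\xi))=\Phi(\xi+\theta).
\]
Let $\zeta\in S(I_{4\delta})$. Rouch\'e's theorem on the disk of radius $3\delta/2$ about $\zeta$ gives a point $\xi$ with $\Phi(\xi)=\zeta$. Then $G^t(\zeta)=\Phi(\xi+t\theta)\in S(I)$ for all $t\geq0$.
\end{proof}

\section{Computability of $J$ for rational maps with rotation domains}\label{sec:results}

\subsection{Computing rotation domains}\label{sec:rot}

Let $g$ be a rational map with $\infty\in J(g)$. Let $U$ be an invariant rotation domain of $g$ with Brjuno rotation number $\theta$, and let $\lambda$ and $h\colon\Delta\to U$ be as in \eqref{eq:lin}. We consider two cases.

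\begin{itemize}
\item[(S)] $U$ is a Siegel disk with center $h(0)=0$. Thus $g(0)=0$ and $g'(0)=\lambda$.
\item[(H)] $U$ is a Herman ring. In this case we are also given a finite union $V\subset U$ of closed squares with vertices in $\bQ(i)$, which contains an invariant curve $h(\{|z|=r\})$.
\end{itemize}

\begin{alg}\label{alg:rot}
\textbf{Listing a rotation domain, given oracles for $g$, $\theta$ and $B(\theta)$.}

(1) \textbf{Enumerate} all \emph{candidates} $(P,I,\delta,\mu,M)$ of the following form. The numbers $\delta\in(0,1)$ and $\mu>0$ are rational, and $M\geq3$ is an integer. The interval $I$ has rational finite endpoints, and $I_{6\delta}$ has non-empty interior. The function $P$ is a Laurent polynomial over $\bQ(i)$. In case (S), $I$ is a half-line and $P$ is a polynomial with $P(0)=0$. In case (H), $I$ is bounded. For each candidate put
\[
\eta=\frac{\delta}{200q_M^2}.
\]

(2) \textbf{Test} the following conditions, for all candidates in parallel.
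\begin{itemize}
\item[(a)] $3B_M(\theta)<\delta$.
\item[(b)] The Laurent polynomial $(P(z)-P(w))/(z-w)$ has modulus greater than $\mu$ on $A(I)\times A(I)$.
\item[(c)] The function $g\circ P$ has no pole on $A(I_\delta)$, and
\[
|g(P(z))-P(\lambda z)|<\mu\eta|z|\qquad\text{for all } z\in\partial A(I_\delta).
\]
\item[(d)] In case (H) only: $V\subset P(\Int A(I_{5\delta}))$.
\end{itemize}

(3) Whenever a candidate passes, \textbf{list} the open set $P(\Int A(I_{6\delta}))$.
\qed
\end{alg}

These steps are effective. Conditions (a)--(c) are strict inequalities for computable numbers, or for computable functions on computable compact sets. Suppose that (b) holds and $\sigma>0$. If the closed disk of radius $\rho$ about $z$ lies in $\Int A(I_\sigma)$, then by Rouch\'e's theorem its image contains the open disk of radius $\mu\rho$ about $P(z)$. These disks, for $z\in\bQ(i)$ and rational $\rho$, exhaust $P(\Int A(I_\sigma))$. That set is therefore lower semi-computable, uniformly in the candidate. So (d) is semi-decidable and step (3) can be carried out.

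We first show that the algorithm makes no mistakes.

\begin{lem}\label{lem:sound}
If a candidate passes, then $P(\Int A(I_{6\delta}))\subset F(g)$.
\end{lem}

\begin{proof}
The function $(g(P(z))-P(\lambda z))/z$ is holomorphic on $A(I_\delta)$; in case (S) its numerator vanishes at $0$. By the maximum principle, the inequality in (c) holds at all non-zero $z\in A(I_\delta)$.

For such $z$, the closed disk $|w-\lambda z|\leq\eta|z|$ lies in $A(I)$, because $\eta\leq\delta/200$. On its boundary, (b) and (c) give
\[
|P(w)-P(\lambda z)|\geq\mu\eta|z|>|g(P(z))-P(\lambda z)|.
\]
By Rouch\'e's theorem, $P$ takes the value $g(P(z))$ inside this disk. Since $P$ is injective on $A(I)$, the map $R=P^{-1}\circ g\circ P$ is holomorphic on $\Int A(I_\delta)$, and $|R(z)/(\lambda z)-1|<\eta$. In case (S) we also have $R(0)=0$ and $R'(0)=\lambda$.

Using the principal logarithm, define on the interior of $S(I_\delta)$
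\[
u(\zeta)=\frac1{2\pi i}\log\frac{R(z)}{\lambda z},\qquad z=e^{2\pi i\zeta}.
\]
Then $|u|\leq\eta$, and $G=\id+\theta+u$ is a lift of $R$. By Lemma~\ref{lem:norm}(3),
\[
\norm{u}_{I_{2\delta}}\leq\frac{2\eta}{\delta}=\frac1{100q_M^2}.
\]

We claim that $G$ has drift $\theta$ in $I_{5\delta}$. In case (S), $u(\zeta)\to0$ uniformly as $\operatorname{Im}\zeta\to\infty$. For given $T$, an orbit segment that starts high enough stays in $S(I_{5\delta})$, and the sum of $|u|$ along it is at most $1$.

In case (H), condition (d) shows that $t\mapsto P^{-1}(h(re^{2\pi it}))$ is a Jordan curve in $A(I_{5\delta})$. Lift it to a continuous map $\gamma\colon\bR\to S(I_{5\delta})$. Then $\gamma(t+1)=\gamma(t)+\nu$, where the winding number $\nu$ is $-1$, $0$ or $1$. By \eqref{eq:lin} and continuity, there is an integer $\ell$ with $G(\gamma(t))=\gamma(t+\theta)+\ell$ for all $t$. Hence
\[
G^T(\gamma(0))=\gamma(T\theta)+T\ell=T(\nu\theta+\ell)+O(1).
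\]
Since $|u|\leq\eta$, it follows that $|(1-\nu)\theta-\ell|\leq\eta$. But $q_M\geq3$, so \eqref{eq:cf} shows that $\dz{\theta}$ and $\dz{2\theta}$ exceed $1/(2q_M)>\eta$. Therefore $\nu=1$ and $\ell=0$, which proves the claim.

By (a), Proposition~\ref{prop:kam} applies to $G$ on the interval $I_{2\delta}$. It shows that the $R$-orbit of every point of $A(I_{6\delta})$ stays in $A(I_{2\delta})$. As $g^t\circ P=P\circ R^t$ along these orbits, the iterates of $g$ are uniformly bounded on the open set $P(\Int A(I_{6\delta}))$. By Montel's theorem this set lies in $F(g)$.
\end{proof}

Next, we show that the algorithm misses no part of $U$.

\begin{lem}\label{lem:complete}
For every compact set $Z\subset U$, there is a candidate that passes and satisfies $Z\subset P(\Int A(I_{6\delta}))$.
\end{lem}

\begin{proof}
In case (H), enlarge $Z$ so that it contains $V$. Choose $I$ and $\delta$ such that $A(I)\subset\Delta$ and $Z\subset h(\Int A(I_{6\delta}))$. As $B(\theta)<\infty$, we can choose $M$ satisfying (a). Since $\infty\notin U$, the map $h$ is holomorphic and injective on $\Delta$. So its difference quotient is holomorphic and has no zero on $\Delta\times\Delta$. Choose $\mu$ smaller than the minimum modulus of this quotient on $A(I)\times A(I)$. These choices fix $\eta$.

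Truncating and rounding the Taylor or Laurent series of $h$, we get functions $P_j$ of the form required in step (1) that converge to $h$ locally uniformly on $\Delta$. Their difference quotients converge as well, so (b) holds for large $j$. The map $g$ has no pole in $U$, since $g(U)=U$. Hence $g(P_j(z))-P_j(\lambda z)$ tends to $g(h(z))-h(\lambda z)=0$ uniformly on $A(I_\delta)$, and (c) holds for large $j$. Finally, Rouch\'e's theorem and the compactness of $Z$ give $Z\subset P_j(\Int A(I_{6\delta}))$ for large $j$. This also gives (d).
\end{proof}

In case (S), $\theta$ is computable from $g$, as $\lambda=g'(0)$. For a ring there is no multiplier, and we argue differently.

\begin{lem}\label{lem:theta}
In case (H), $\theta$ is computable from $g$.
\end{lem}

\begin{proof}
Fix $x\in U\cap\bQ(i)$ and put $\varphi=h^{-1}/h^{-1}(x)$, so that $\varphi(g^t(x))=\lambda^t$. By Runge's theorem, some rational function $\varphi_0$ over $\bQ(i)$ is within $1/10$ of $\varphi$ on the invariant curve through $x$. We build $x$ and $\varphi_0$ into the machine. From the argument of $\varphi_0(g^{2^j}(x))$ it computes $2^j\theta$ modulo $1$, with error less than $1/20$.

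Suppose that $\theta$ is known modulo $1$ with error less than $2^{-j}/20$. The estimate for $2^{j+1}\theta$ gives possible values of $\theta$ spaced $2^{-j-1}$ apart, one of which has error less than $2^{-j-1}/20$. That one is the nearest to the previous estimate. By induction, $\theta$ is obtained to any precision.
\end{proof}

\subsection{Computability of $J$}\label{sec:julia}

\begin{defn}
A \emph{trap} for $f$ is an open set $W\subset F(f)$ that meets the forward orbit of every point of $F(f)$.
\end{defn}

Algorithm~\ref{alg:rot} supplies the part of a trap that belongs to the rotation domains. The other parts are standard \cite{BBY,BY2009}. We include them because Theorem~\ref{thm:main} requires knowing exactly which data they use.

\begin{lem}\label{lem:basins}
\begin{enumerate}
\item One machine, with an oracle for $f$, lists an open subset of $F(f)$ that contains all attracting periodic points.
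\item Suppose that $g(z)=z+az^{\nu+1}+O(z^{\nu+2})$ is a rational map, with $a\neq0$ and $\nu\geq1$. One machine, given $\nu$ and an oracle for $g$, lists an open subset of $F(g)$ that meets every orbit converging to $0$ without landing on $0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), list the ideal balls $D$ for which $f^k(\overline D)\subset D$ for some $k\geq1$. This condition is semi-decidable. Such balls lie in $F(f)$ by Montel's theorem, and every attracting periodic point lies in one of them.

For (2), write $g(z)=z(1+z^\nu b(z))$, where $b$ is a rational function with $b(0)=a$. Its coefficients are computable from $g$ and $\nu$. Put $w(z)=-1/(\nu az^\nu)$. Then
\[
w(g(z))-w(z)=\frac{b(z)}{\nu a}\sum_{j=1}^{\nu}(1+z^\nu b(z))^{-j}.
\]
The right side equals $1$ at $z=0$. Search for a rational $r>0$ such that it is holomorphic and within $1/2$ of $1$ on $|z|\leq r$. Choose a rational $\rho>1/(\nu|a|r^\nu)$, and list $W=\{z\neq0:\operatorname{Re}w(z)>\rho\}$.

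This set lies in $\{|z|<r\}$, where each application of $g$ increases $\operatorname{Re}w$ by at least $1/2$. So $W$ is bounded and forward invariant, and thus lies in $F(g)$. For the same reason, every orbit converging to $0$ without landing on it enters $W$.
\end{proof}

We now refine boxes from the outside, and use periodic points to decide when to stop. This two-sided scheme appears in \cite{BBY}, and we phrase it with boxes, as in the algorithm for saddle sets in \cite{BW}.

\begin{alg}\label{alg:julia}
\textbf{Computing a $2^{-n}$-approximation of $J(f)$, given an oracle for $f$ and a list of ideal balls whose union is a set $W\subset F(f)$.}

(1) \textbf{Compute} a rational Lipschitz constant $L\geq1$ for $f$ in the chordal metric.

(2) \textbf{Start} a search for repelling periodic points. For all $k$, and with increasing precision, enclose the fixed points of $f^k$ in small balls. Whenever a ball of radius at most $2^{-n-3}$ encloses such a point, and the spherical derivative of $f^k$ is verified to exceed $1$ on its closure, record its ideal center. Let $\Psi_j$ be the finite set recorded in the first $j$ steps.

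(3) For $j=n+2,n+3,\dots$, \textbf{divide} the square $[-1,1]^2$, in each of the two charts $z$ and $1/z$, into boxes of side $2^{-j}$. These boxes cover $\Chat$, and each lies within distance $2^{1-j}$ of its center.

(4) Consider each box, with center $c$, each $t\leq j$, and each ball of $W$ listed in the first $j$ steps, with center $y$ and radius $\rho$. Compute a rational $D$ within $2^{-j}$ of $d(f^t(c),y)$. \textbf{Discard} the box if, for one of these choices,
\[
D+2^{-j}+2^{1-j}L^t<\rho.
\]

(5) If the center of every remaining box is at distance less than $2^{-n-1}$ from a point of $\Psi_j$, \textbf{output} $\Psi_j$ and halt. Otherwise go on to $j+1$.
\qed
\end{alg}

\begin{lem}\label{lem:halting}
Any output of Algorithm~\ref{alg:julia} is within Hausdorff distance $2^{-n}$ of $J(f)$. If $W$ is a trap, the algorithm halts.
\end{lem}

\begin{proof}
A discarded box is mapped into $W$ by an iterate of $f$, so it lies in $F(f)$. Thus the remaining boxes cover $J(f)$. When the algorithm halts, every point of $J(f)$ is within $2^{1-j}+2^{-n-1}\leq2^{-n}$ of $\Psi_j$. Conversely, every point of $\Psi_j$ is within $2^{-n-3}$ of a repelling periodic point.

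Now let $W$ be a trap. Every repelling periodic point is eventually detected in step (2), and these points are dense in $J(f)$. By compactness there is a $j_0$ such that the open $2^{-n-1}$-neighborhood of $\Psi_{j_0}$ contains $J(f)$. Its complement $Z$ is a compact subset of $F(f)$. So $Z$ is covered by finitely many sets of the form $\{z:d(f^t(z),y)<\rho-\tau\}$, where $\tau>0$ and $y,\rho$ describe a listed ball. For all large $j$, step (4) therefore discards every box with center in $Z$, and the test in step (5) succeeds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brjuno}]
By Lemma~\ref{lem:halting}, it suffices to list a trap. By Theorem~\ref{thm:class}, $f$ has finitely many parabolic cycles and finitely many cycles of rotation domains. We build the following finite data into the machine:
\begin{itemize}
\item the period of one repelling periodic point $y$, and an ideal ball isolating it;
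\item the same data for one point of each parabolic cycle, together with an iterate whose multiplier there is $1$ and the corresponding integer $\nu$;
\item the same data for the center of one disk in each cycle of Siegel disks;
\item the period of one ring in each cycle of Herman rings, together with a set $V$ and the data of Lemma~\ref{lem:theta}, in the coordinate chosen next.
\end{itemize}
The chosen periodic points are then computable from $f$. For each cycle, conjugate the appropriate iterate of $f$ by a M\"obius map, computable from $f$, which sends $y$ to $\infty$ and sends the parabolic point or the center, if there is one, to $0$.

For parabolic cycles, apply Lemma~\ref{lem:basins}(2). For rotation domains, compute the rotation number from the multiplier or by Lemma~\ref{lem:theta}, and run Algorithm~\ref{alg:rot} with the oracle for its Brjuno sum. Transport all listed sets back to the original coordinate, and add the set of Lemma~\ref{lem:basins}(1).

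The union $W$ is lower semi-computable from the oracles. It lies in $F(f)$ by Lemmas~\ref{lem:sound} and~\ref{lem:basins}. By Lemma~\ref{lem:complete}, it contains one domain from each cycle of rotation domains. By Lemma~\ref{lem:basins}, it meets every orbit in an attracting or parabolic basin. Theorem~\ref{thm:class} now shows that $W$ is a trap.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dioph}]
We saw that each rotation number $\theta_i$ is computable from $f$. If it is Diophantine, we build an exponent $\kappa$ into the machine, and Lemma~\ref{lem:dioph} computes $B(\theta_i)$ from $f$. The first statement then follows from Theorem~\ref{thm:brjuno}.

Hence, if the Julia set of $f_c(z)=z^2+c$ is not computable from $c$, then $f_c$ has a cycle with multiplier $e^{2\pi i\theta}$, where $\theta$ is Liouville. Fix its period $k$. The pairs $(c,\lambda)$ such that $f_c^k$ has a fixed point in $\bC$ with multiplier $\lambda$ form an algebraic curve. For $|\lambda|=1$, the corresponding parameters $c$ lie in the Mandelbrot set, which is bounded, so there are finitely many of them. Apart from finitely many $\lambda$ on the unit circle, they are given locally by finitely many holomorphic functions of $\lambda$.

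The Liouville numbers have Hausdorff dimension zero. This property is preserved by locally Lipschitz maps and by countable unions, which proves the second statement.
\end{proof}

\section{Uniform computability for algebraic coefficients}\label{sec:algebraic}

The proof of Theorem~\ref{thm:brjuno} builds information about $f$ into the machine. When the coefficients are algebraic, the machine can find the information about periodic points by itself. It never learns that it has found all the non-repelling cycles, but the stopping rule of Algorithm~\ref{alg:julia} makes this unnecessary.

\begin{alg}\label{alg:algebraic}
\textbf{Computing a $2^{-n}$-approximation of $J(f)$ for a rational map $f$ with algebraic coefficients.}

(1) For $k=1,2,\dots$, \textbf{compute} exactly the points of period $k$ and their multipliers. These are algebraic. Wait until a repelling point $y$ has been found.

(2) For each periodic point $x$ with multiplier $\lambda$, including those found before $y$, \textbf{decide} whether $|\lambda|=1$. If so, decide whether $\lambda$ is a root of unity, by comparing its minimal polynomial with the finitely many cyclotomic polynomials of the same degree. Choose an algebraic M\"obius coordinate in which $x=0$ and $y=\infty$.

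(3) If $\lambda$ is a root of unity, let $g$ be an iterate of $f$ that fixes $x$ with multiplier $1$. \textbf{Compute} exactly the first non-zero Taylor coefficient of $g(z)-z$, and hence $\nu$. Start the machine of Lemma~\ref{lem:basins}(2).

(4) If $|\lambda|=1$ and $\lambda$ is not a root of unity, let $g=f^k$, where $k$ is the period of $x$. \textbf{Start} Algorithm~\ref{alg:rot} in case (S), with the oracles for $\theta$ and $B(\theta)$ supplied by Corollary~\ref{cor:baker}.

(5) \textbf{Run} all these processes in parallel with the machine of Lemma~\ref{lem:basins}(1). Let $W$ be the union of the sets they list, in the original coordinate. At the same time, run Algorithm~\ref{alg:julia} with this list, and return its output.
\qed
\end{alg}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Step (1) finds a repelling point by Theorem~\ref{thm:class}. In step (4), $\theta$ is a Brjuno number by Corollary~\ref{cor:baker}, so $x$ is the center of a Siegel disk and Algorithm~\ref{alg:rot} applies. Lemmas~\ref{lem:sound} and~\ref{lem:basins} give $W\subset F(f)$. By Lemma~\ref{lem:halting}, any output is correct.

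Every periodic point of $f$ is eventually examined. So $W$ meets every orbit in an attracting or parabolic basin, and by Lemma~\ref{lem:complete} it contains every Siegel disk. If $f$ has no Herman ring, then $W$ is a trap by Theorem~\ref{thm:class}, and the algorithm halts by Lemma~\ref{lem:halting}. By Theorem~\ref{thm:class}, this covers all polynomials and all quadratic rational maps.
\end{proof}

\subsection*{Future work}

Theorem~\ref{thm:main} does not cover algebraic rational maps with a Herman ring. The rotation number of a ring is not the argument of a multiplier, so Baker's theorem does not apply to it. By Corollary~\ref{cor:dioph}, a non-computable Julia set with algebraic coefficients would require a Herman ring with a Liouville rotation number. We do not know whether such a ring exists.

We have also proved no bound on the running time of Algorithm~\ref{alg:algebraic}. It would be interesting to obtain one, even for a single quadratic polynomial with rational coefficients and a Siegel disk.

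\appendix

\section{Examples of maps with rotation domains}

\begin{exmp}\label{exmp:decimal}
Let $\lambda=(3+4i)/5$. It has modulus one and is not a root of unity, since the only roots of unity in $\bQ(i)$ are $\pm1$ and $\pm i$. For
\[
c=\frac\lambda2-\frac{\lambda^2}4=0.37+0.16i,
\]
the polynomial $z^2+c$ has the fixed point $\lambda/2$, with multiplier $\lambda$. By Corollary~\ref{cor:baker} this point is the center of a Siegel disk. By Theorem~\ref{thm:main} the Julia set is computable.
\end{exmp}

\begin{exmp}
Let $\lambda_1=(3+4i)/5$ and $\lambda_2=(5+12i)/13$. The quadratic rational map
\[
f(z)=\frac{z(z+\lambda_1)}{1+\lambda_2z}
\]
fixes $0$ and $\infty$, with multipliers $\lambda_1$ and $\lambda_2$. It has two Siegel disks, and Theorem~\ref{thm:main} applies to it.
\end{exmp}

\begin{exmp}
For real $t$, the cubic map
\[
f_t(z)=e^{2\pi it}z^2\,\frac{z-4}{1-4z}
\]
restricts to an analytic diffeomorphism of the unit circle. When its rotation number is Diophantine, the circle lies in a Herman ring; see \cite{Milnor}. The points $0$ and $\infty$ are superattracting, so Shishikura's inequality \cite{Shishikura} leaves room for no other rotation domain. By Corollary~\ref{cor:dioph}, $J(f_t)$ is computable from $t$.
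\end{exmp}

\end{document}
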